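\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{Claim}{Claim}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathfrak h}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}

\title[Complete scrambling in the SYK model]{Complete scrambling and the scramblon formula in the Sachdev--Ye--Kitaev model at infinite temperature}
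\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Sachdev--Ye--Kitaev model of $n$ Majorana fermions at infinite temperature, for any fixed even interaction order $q\ge4$. We find the almost sure limit of the out-of-time-order correlator, and of the law of the operator size, throughout the window $t=\lambda^{-1}\log n+O(1)$, where $\lambda$ is the Lyapunov exponent. The limits are the scramblon formulas predicted by Stanford--Yang--Yao, Gu--Kitaev--Zhang and Zhang--Gu. We also show that the scramblon amplitude is almost surely positive. Hence the correlator decays to zero across the window, the size saturates at $n/2$, and Hayden--Preskill recovery succeeds in logarithmic time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a chaotic quantum system with $n$ degrees of freedom, the Heisenberg evolution turns a simple operator into one that involves the whole system. Hayden and Preskill \cite{HP} and Sekino and Susskind \cite{SS} proposed that the fastest systems, black holes among them, do this in a time of order $\log n$. The standard candidate is the Sachdev--Ye--Kitaev (SYK) model \cite{SY,Ki,MS}, in which Majorana fermions $\psi_1,\dots,\psi_n$ interact in groups of $q$ through Gaussian couplings that do not depend on time.

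Scrambling is measured by the out-of-time-order correlator (OTOC) $-\tr\psi_1(t)\psi_2\psi_1(t)\psi_2$, or by the \emph{size} of $\psi_1(t)$, which is the number of fermions in a typical monomial of its expansion. The OTOC is expected to behave as $1-Ce^{\lambda t}/n$ at first, and then to fall to zero. In the second stage all orders in $1/n$ contribute. Their formal resummation is the \emph{scramblon formula}, which we prove here. The precise version of the following statement is Theorem \ref{thm:main}.

\begin{Claim}
Fix an even $q\ge4$. There are $\lambda>0$, times $t_n=\lambda^{-1}\log n+O(1)$ and a random variable $W>0$ of mean one such that, almost surely,
\[-\tr\psi_1(t_n+u)\psi_2\psi_1(t_n+u)\psi_2\underset{n\to\infty}\longrightarrow\E\exp\big(-2e^{\lambda u}WW'\big),\]
where $W'$ is an independent copy of $W$. The size of $\psi_1(t_n+u)$, divided by $n$, converges in law to $\frac12\big(1-f(2e^{\lambda u}W)\big)$, where $f$ is the Laplace transform of $W$.
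\end{Claim}

\begin{remark}
We treat only infinite temperature. The limit $n\to\infty$ is taken before $u\to\infty$, so nothing is asserted about times much larger than $t_n$.
\end{remark}

\subsection{State of the art}
The exponent $\lambda$ was computed from ladder diagrams by Kitaev \cite{Ki} and by Maldacena and Stanford \cite{MS}. Roberts, Stanford and Streicher \cite{RSS} described $\psi_1(t)$ at $n=\infty$ as a quantum walk on a graph of trees, and we use their walk. Qi and Streicher \cite{QS} related the size to Schwinger--Dyson equations for two copies of the system. The general form of the late-time OTOC was conjectured by Stanford, Yang and Yao \cite{SYY}. Gu, Kitaev and Zhang \cite[(2.4)]{GKZ} derived it from a single-mode ansatz by resumming an asymptotic series, and Zhang and Gu \cite{ZG} deduced the law of the size. These derivations are not rigorous.

The rigorous results on SYK scrambling that we know of are lower bounds on the scrambling time. Lucas \cite{Lu} proved a bound $c\log n$ at infinite temperature, for Rademacher couplings; see also \cite{Ch}. For $q=4$, Ma, Li and Deng \cite{MLD} proved the bound $(1-o(1))\frac\beta{2\pi}\log n$ at every inverse temperature $\beta>0$. These bounds do not show that scrambling takes place. The equilibrium theory is more advanced \cite{GPSZ,He}.

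Scrambling in logarithmic time is known for Brownian Hamiltonians \cite{LSHOH} and for circuits \cite{BF,SMLBH}, where fresh randomness is available at every step. Lashkari {\it et al.} \cite{LSHOH} asked for an example with a simple time-independent Hamiltonian, and obtained a weak form of scrambling for an Ising model. Corollary \ref{cor} shows that the SYK model is such an example, for messages of bounded length.

\section{Definition of the system and strategy of the proof}

\subsection{The Hamiltonian dynamics}
Let $n$ be even and $r:=q-1$. The $\psi_j$ are Hermitian matrices with $\{\psi_j,\psi_l\}=2\delta_{jl}$, and $\tr$ is the normalized trace. The ordered products $\psi_S$, $S\subset[n]$, are orthonormal. We set
\[H:=\frac\sigma2\sum_{|I|=q}J_I\Gamma_I,\qquad\Gamma_I:=i^{q/2}\psi_I,\qquad\sigma^2:=\frac{r!}{n^r},\]
where the $J_I$ are independent standard Gaussians. The couplings for different $n$ may have any joint law.

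Let $\cH$ be the Hilbert space of random combinations of the $\psi_S$, with $\la X,Y\ra:=\mathbb E\tr X^*Y$. We put $L:=[H,\cdot\,]$ and $X(t):=e^{itL}X$. The size operator is $N\psi_S:=|S|\psi_S$. The \emph{size law} of a unitary $\sum x_S\psi_S$ is the probability measure $\sum|x_S|^2\delta_{|S|/n}$.

We use three symmetries without comment. The trace is invariant under the evolution, the labels are exchangeable, and $J\mapsto-J$ reverses time.

\subsection{The walk on trees and the Lyapunov exponent}
Let $\h$ be the $\ell^2$ space over the finite ordered rooted trees in which every node has $0$ or $r$ children. Then $\h=\mathbb C\Omega\oplus\h^{\otimes r}$, where $\Omega$ is the tree with one node. On $\h$, the operator $N$ counts the leaves and $K$ the internal nodes. The operator $\ell_+$ sums over the ways of giving $r$ children to a leaf. Set $\ell_-:=\ell_+^*$, $\ell:=\ell_++\ell_-$, and
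\[\varphi(t):=e^{it\ell}\Omega,\qquad G(t):=\la\Omega,\varphi(t)\ra=\int e^{it\omega}\rho(\mathrm d\omega),\qquad m(t):=\la\varphi(t),N\varphi(t)\ra.\]
The probability measure $\rho$ is even, with variance one. With $\tilde G$ the Laplace transform of $G$, define for $z>0$
\begin{equation}\label{eq:ladder}
g_z(\omega):=|\tilde G(\tfrac z2+i\omega)|^2,\qquad T_zf:=r\sqrt{g_z}\;\rho^{*(r-1)}*(\sqrt{g_z}f)\quad\text{on }L^2(\R).
\end{equation}
This is the ladder kernel of \cite{Ki,MS}.

\begin{prop}\label{prop:m}
There is a unique $\lambda>0$ with $\|T_\lambda\|=1$. On $[0,\infty)$, the function $m$ is strictly increasing and $C^{-1}e^{\lambda t}\le m(t)\le Ce^{\lambda t}$. Moreover $G(t)\to0$ as $t\to\infty$, and $m(T+t)/m(T)\to e^{\lambda t}$ as $T\to\infty$.
\end{prop}

We define $t_n$ by $m(t_n)=n$. Thus $t_n=\lambda^{-1}\log n+O(1)$.

\subsection{Convergence to the two-replica equation}
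Fix $k\ge1$ and $A:=[k]$. On operators with the parity of $k$, define the self-adjoint contractions
\[F_n(t,s)Y:=\frac{(-1)^k}n\sum_j\psi_j(t)\,Y\,\psi_j(s).\]
In particular $F_n(0,0)=1-2N/n$. As functions of two times, $G$ means $G(t-s)$ and $e_z$ means $e^{z(t+s)/2}$. The \emph{two-replica equation} for $F=G-\delta$ is
\begin{equation}\label{eq:SD}
\delta=\cR(G^r-F^r),\qquad\cR\Theta(t,s):=\int_{-\infty}^t\int_{-\infty}^sG(t-u)G(s-v)\Theta(u,v)\ud v\ud u.
\end{equation}
An \emph{admissible field} is a measurable random function $F:\R^2\to[-1,1]$ that solves \eqref{eq:SD} and satisfies $(\E|\delta|^{3/2})^{2/3}\le Ce_\lambda$ for some $C$. We write $\E$ for expectations of limiting objects.

\begin{theorem}\label{thm:field}
Let $X:=\psi_A(-t_n)$. Every sequence $n\to\infty$ has a subsequence, and an admissible field $F$, such that for all $p$ and all times
\begin{equation}\label{eq:mom}
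\la X,F_n(u_1,s_1)\cdots F_n(u_p,s_p)X\ra\longrightarrow\E\,F(u_1,s_1)\cdots F(u_p,s_p).
\end{equation}
Moreover, with $C_0$ independent of $k$,
\begin{equation}\label{eq:lln}
\limsup_{t\to-\infty}\E\big|\tfrac12e^{-\lambda t}\delta(t,t)-k\big|\le C_0\sqrt k.
\end{equation}
\end{theorem}

The admissible fields are described by the following result.

\begin{theorem}\label{thm:class}
As $T\to\infty$, the measures $\la\varphi(T+\frac\tau2),1_{N/m(T)\in\mathrm dy}\,\varphi(T-\frac\tau2)\ra$ converge weakly to real measures $h_\tau$ on $[0,\infty)$, none of which charges $0$. The measure $h_0$ is the law of a variable $W>0$ of mean one. Put
\[Z_\xi(t,s):=\int\exp\big(-\xi e^{\lambda(t+s)/2}y\big)\,h_{t-s}(\mathrm dy).\]
Every admissible field equals $Z_{2Y}$, where $Y$ is the $L^1$ limit of $\frac12e^{-\lambda t}\delta(t,t)$ as $t\to-\infty$.
\end{theorem}

\subsection{Derivation of the scramblon formula}
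Let $f(\xi):=\E e^{-\xi W}$, and let $W_1,W_2,\dots$ be independent copies of $W$.

\begin{theorem}\label{thm:main}
Fix an even $q\ge4$, an integer $k\ge1$ and $u,\tau,\tau'\in\R$. The following hold almost surely as $n\to\infty$.
\begin{enumerate}
\item[(i)] If $s_1-s_2=\tau$, $s_3-s_4=\tau'$ and $\frac12(s_1+s_2-s_3-s_4)=t_n+u$, then
\[-\tr\psi_1(s_1)\psi_2(s_3)\psi_1(s_2)\psi_2(s_4)\longrightarrow\iint\exp\big(-2e^{\lambda u}yy'\big)\,h_\tau(\mathrm dy)\,h_{\tau'}(\mathrm dy').\]
\item[(ii)] The size law of $\psi_A(t_n+u)$ converges weakly to the law of
\[\tfrac12\Big(1-f\big(2e^{\lambda u}(W_1+\dots+W_k)\big)\Big).\]
\end{enumerate}
As $u\to\infty$, the first limit tends to $0$ and the second to the Dirac mass at $1/2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Concentration.} Writing $\partial_I:=\partial/\partial J_I$, we have
\begin{equation}\label{eq:dJ}
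\partial_I\psi_j(t)=\frac{i\sigma}2\int_0^t[\Gamma_I(u),\psi_j(t)]\ud u.
\end{equation}
By Bessel's inequality, $\sum_I|\tr\Gamma_IU|^2\le1$ for any unitary $U$. So the trace of a bounded number of fermions at times $O(\log n)$ is $O(\sigma\log n)$-Lipschitz in $J$. The moments of the size law are combinations of averages of such traces. By Gaussian concentration and the Borel--Cantelli lemma, it suffices to treat expectations. (See \cite{ACKK} for similar arguments.)

We work along a subsequence on which Theorem \ref{thm:field} holds for every $k$; the limits we find will not depend on it. By Theorem \ref{thm:class}, the fields are $Z_{2Y_k}$, and $\E|Y_k-k|\le C_0\sqrt k$.

\emph{Proof of} (ii). Let $B$ be a set of $l$ labels disjoint from $A$. Expanding $F_n(u,u)^l$ gives
\begin{equation}\label{eq:AB}
(-1)^{kl}\,\mathbb E\tr\psi_A^*\,\psi_B(t_n+u)\,\psi_A\,\psi_B(t_n+u)^*\longrightarrow\E f(2e^{\lambda u}Y_k)^l.
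\end{equation}
The left side is symmetric in $A$ and $B$. Hence $\E f(xY_k)^l=\E f(xY_l)^k$ for all $x>0$. Take $x=\xi/l$ and let $l\to\infty$. Since $f'(0)=-1$ and $Y_l/l\to1$, we get $\E e^{-\xi Y_k}=f(\xi)^k$. The right side of \eqref{eq:AB} is also the limit of the $l$-th moment of $1-2N/n$, so (ii) follows.

\emph{Proof of} (i). Take $k=1$ and $X_b:=\psi_2(-t_n+b)$, with $b=\tau'/2$. The function $x\mapsto Z_{f^{-1}(x)}(t,s)$ extends continuously to $[-1,1]$. By Theorems \ref{thm:field} and \ref{thm:class}, $F_n(t,s)$ acts on $X_{\pm b}$ as this function of $F_n(0,0)$, up to $o(1)$ in norm. Take a limit point of the spectral measure of $F_n(0,0)$ between $X_{-b}$ and $X_b$. It is carried by $(0,1]$, so we may write it as a measure $\nu$ in the variable $y=\frac12f^{-1}(x)$. Then
\[\la X_{-b},F_n(t,s)^lX_b\ra\longrightarrow\int Z_{2y}(t,s)^l\,\nu(\mathrm dy).\]
When $s=t$ we can exchange the roles of $\psi_2$ and of the $l$ other fermions, as above. This gives
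\[\int f(2e^{\lambda t}y)^l\,\nu(\mathrm dy)=\E Z_{2e^{\lambda t}Y_l}(b,-b).\]
With $2e^{\lambda t}=\xi/l$ and $l\to\infty$, we obtain $\int e^{-\xi y}\nu(\mathrm dy)=Z_\xi(b,-b)$. Thus $\nu=h_{\tau'}$. The case $l=1$, $t=u+\tau/2$, $s=u-\tau/2$ is (i).

The last assertion holds because no $h_\tau$ charges $0$.
\end{proof}

\begin{corollary}\label{cor}
The following hold almost surely.
\begin{enumerate}
\item[(i)] For $0<\gamma<1/2$, the mean size of $\psi_1(t)$ first reaches $\gamma n$ at time $t_n+u_\gamma+o(1)$, where $\E\exp(-2e^{\lambda u_\gamma}W_1W_2)=1-2\gamma$.
\item[(ii)] Let $A,B$ be fixed disjoint sets of $2a$ and $2d$ labels, that is, systems of $a$ and $d$ qubits. Put
\[\Delta_n(t):=4^{-a-d}\sum_{A'\subset A,\ B'\subset B}\tr\psi_{A'}^*\psi_{B'}(t)\psi_{A'}\psi_{B'}(t)^*.\]
Then $\lim_{u\to\infty}\lim_{n\to\infty}\Delta_n(t_n+u)=4^{-a}+4^{-d}-4^{-a-d}$, as for a Haar unitary.
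\end{enumerate}
\end{corollary}

Yoshida and Kitaev \cite{YK} construct a Hayden--Preskill decoder with input $A$, output $B$ and fidelity at least $(4^a\Delta_n)^{-1}$. By (ii), the limiting fidelity is at least $(1+4^{a-d})^{-1}$.

\begin{proof}
The mean size divided by $n$ is Lipschitz in $t$, with constant $2(\tr|[H,\psi_1]|^2)^{1/2}\to2$. Concentration on a fine grid makes it uniformly close to its expectation on $[0,2t_n]$. That expectation is at most $Ce^{\lambda(t-t_n)}$, by \eqref{eq:true} below. Now (i) follows from Theorem \ref{thm:main}. For (ii), the terms with $A'$ and $B'$ both nonempty vanish in the limit, by \eqref{eq:AB} and $Y_k>0$.
\end{proof}

\noindent\textbf{Notations.} We write $a\lesssim b$ for $a\le Cb$. Constants $C,c>0$ may depend on $q$ and $k$, while $C_0$ depends only on $q$. The \emph{Schur test} is the bound $a\sqrt{pp'}$ on the norm of a matrix with entries of modulus at most $a$, of which at most $p$ per column and $p'$ per row are nonzero.

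\subsection{Strategy of the proof of Theorem \ref{thm:field}}
Gaussian integration by parts gives \eqref{eq:SD} on bounded time intervals. The difficulty is to reach the beginning of the window, a time of order $\log n$ away.

We expand $\psi_A(t)$ in Hermite polynomials of the couplings. The evolution becomes a quantum walk on hypergraphs, and operator bounds reduce to counting. At the times of interest the hypergraphs have many cycles, so we do not compare them with trees in norm. We compare the observables that are sums of functions of small pendant trees, the fringe sums of Aldous \cite{Al}. One of them plays the part of the Kesten--Stigum martingale \cite{KS}.

Hypergraphs that grow too fast are discarded, and unitarity bounds their effect at all later times. This way of stopping an expansion comes from kinetic theory \cite{EY,BGS}. We implement it by a damping, similar to the one used numerically in \cite{RKP}.

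A second difficulty is that a size $\e n$ only gives $|\delta(t,s)|\lesssim\sqrt\e$ for $t\ne s$. Our uniqueness argument for \eqref{eq:SD} needs $O(\e)$. We gain the missing factor by showing that the hypergraphs have few small components.

The sections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:hyper} sets up the hypergraph expansion.
\item Section \ref{sec:dilute} follows the evolution until the size is a small fraction of $n$.
\item Section \ref{sec:small} bounds the effect of small components.
\item Section \ref{sec:main} derives \eqref{eq:SD} and proves Theorem \ref{thm:field}.
\item The appendices concern only the limiting objects. They prove Propositions \ref{prop:m} and \ref{prop:a} and Theorem \ref{thm:class}.
\end{itemize}

\section{Development along hypergraphs}\label{sec:hyper}

\subsection{Configurations and moves}
A \emph{configuration} $x=(x_I)$ is a finite multiset of $q$-subsets of $[n]$, called edges. The elements of $A$ are called \emph{roots}. The degree of a vertex is $d_v:=1_{v\in A}+\sum_{I\ni v}x_I$. A vertex is \emph{free} if $d_v=0$, and is a \emph{leaf} if $d_v=1$. Let $S(x)$ be the set of vertices of odd degree.

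Let $\mathrm{He}_x(J)$ be the normalized Hermite polynomials. The vectors $\mathbf e_x:=\mathrm{He}_x\,\psi_{S(x)}$ are orthonormal, and their span is invariant under $L$. We work in this span. Indeed,
\[L\mathbf e_x=\sigma\sum_{|I\cap S(x)|\text{ odd}}\big(\sqrt{x_I+1}\,\mathrm{He}_{x+I}+\sqrt{x_I}\,\mathrm{He}_{x-I}\big)\,\Gamma_I\psi_{S(x)}.\]
Each term is a \emph{move}, which adds or removes one edge. Let $K$ be the number of edges and $\cK:=K+1$. At most $C\cK$ vertices are not free.

At most $Nn^r/r!$ moves add an edge to $x$. At most $K$ remove one, counted with multiplicity, and this count absorbs the square roots. By the Schur test, the matrix $|L|$ of absolute values satisfies
\begin{equation}\label{eq:L}
\big\||L|\cK^{-1}\big\|\lesssim1,\qquad\text{hence}\qquad|\la Y,[L,\cK^{2p}]Y\ra|\le C_p\|\cK^pY\|^2.
\end{equation}
So the flow of $iL-\beta(u)\cK$, for any continuous $\beta\ge0$, is a contraction and grows at most as $e^{C_pu}$ in the norm $\|\cK^p\cdot\|$. It is constructed by truncating $K$, and these bounds justify the differentiations below. The same holds for $\ell$ on $\h$.

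An added edge contains at least one vertex that is not free. If it contains exactly one, the move is a \emph{grafting} and its reverse is a \emph{pruning}. These are the \emph{tree moves}. The \emph{defect} of a configuration is
\[D:=\sum_{d_v\ge1}\Big\lfloor\frac{d_v-1}2\Big\rfloor+\#\{\text{components with an edge and no root}\}+\big|(r-1)K+k-N\big|.\]
Tree moves preserve $D$, and other moves change it by $O(1)$. Also $D\lesssim\cK$ and $\cK\le1+N+D$.

\begin{lemma}\label{lem:D}
We have $|\la Y,[L,D]Y\ra|\lesssim n^{-1/2}\|\cK Y\|\,\|D^{1/2}Y\|+n^{-1}\|\cK Y\|^2$.
\end{lemma}

\begin{proof}
There are $O(\cK^2n^{q-2})$ additions with exactly two non-free vertices. By parity one of the two has even degree, so it has degree at least $3$ afterwards. At most $4D$ edges meet a vertex of degree at least $3$. The Cauchy--Schwarz inequality gives the first term. The additions with at least three non-free vertices number $O(\cK^3n^{q-3})$, against at most $K$ removals. They give the second term.
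\end{proof}

\subsection{Labelled trees}
A \emph{labelled tree} $\theta$ at $v$ is a set of edges built from the single vertex $v$ by successive graftings at leaves. Let $\Gamma_\theta$ be the product of the $\Gamma_I$, $I\in\theta$, with later edges on the left. It does not depend on the order of construction, because disjoint edges commute.

For $f\in\h$, let $\bar f(\theta)$ be $\sigma^{|\theta|}$ times the average of $f$ over the $(r!)^{|\theta|}$ orderings of $\theta$. An ordered tree with $j$ internal nodes has at most $n^{rj}$ labellings at $v$. By Jensen's inequality,
\begin{equation}\label{eq:bar}
\sum_{\theta\text{ at }v}|\bar f(\theta)|^2\le\|f\|^2.
\end{equation}
The definitions also give
\[\overline{\ell_+f}(\theta)=\sigma\sum_{I\text{ terminal}}\bar f(\theta-I),\qquad\overline{\ell_-f}(\theta)=\sigma^{-1}\sum_{w\text{ leaf}}\bar f(\theta+I_w),\]
where $I_w$ is any edge grafted at $w$. If $n'$ vertices are free, there are $\binom{n'}r$ choices of $I_w$. Therefore, on superpositions with coefficients $\bar f(\theta)\Gamma_\theta$,
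\begin{equation}\label{eq:inter}
\text{graftings act as }\ell_+,\qquad\text{prunings act as }\sigma^2\tbinom{n'}r\ell_-=\big(1-O(\cK/n)\big)\ell_-.
\end{equation}

Define $\iota:\h^{\otimes k}\to\cH$ by $\iota f:=\sum\bar f(\theta)\,\mathrm{He}_\theta\,\Gamma_\theta\psi_A$. The sum is over forests $\theta$ of $k$ disjoint labelled trees, one at each root. This is a contraction and $N\iota=\iota N$. On $\h^{\otimes k}$, the operators $\ell,N,K$ are summed over the factors.

\begin{lemma}\label{lem:early}
If $\chi'=(iL-\beta\cK)\chi$, $\chi(0)=\psi_A$ and $0\le\beta\le n^{-1/2}$, then
\[\big\|\cK\big(\chi(u)-\iota\varphi(u)^{\otimes k}\big)\big\|\lesssim e^{Cu}n^{-1/2}.\]
\end{lemma}

\begin{proof}
By the Schur test, the moves that are not tree moves are $O(\cK^{3/2}n^{-1/2})$. With \eqref{eq:inter}, this gives $\|\cK(L\iota-\iota\ell)f\|\lesssim n^{-1/2}\|\cK^3f\|$. Apply Duhamel's formula and \eqref{eq:L}.
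\end{proof}

\section{Estimation of the dilute regime}\label{sec:dilute}

Set $\e_u:=e^{\lambda u}/n$ and $\beta(u):=\e_u^{-1/4}/n$. Let $\chi$ solve $\chi'=(iL-\beta\cK)\chi$ with $\chi(0)=\psi_A$. This section proves the following bounds.

\begin{prop}\label{prop:dilute}
There is $\bar\e>0$ such that, for large $n$ and all $t\ge0$ with $\e_t\le\bar\e$,
\begin{gather}
\|\cK\chi(t)\|+\sqrt n\,\|D^{1/2}\chi(t)\|\lesssim e^{\lambda t},\qquad\|\psi_A(t)-\chi(t)\|\lesssim\e_t^{3/4},\label{eq:d1}\\
\|(N-km(t))\chi(t)\|\le(C_0\sqrt k+C\e_t^c)\,e^{\lambda t}.\label{eq:d2}
\end{gather}
\end{prop}

It follows that, for all $t\ge0$,
\begin{equation}\label{eq:true}
\|N^{1/2}\psi_A(t)\|^2\lesssim e^{\lambda t},\qquad\sum_I\|\partial_I\psi_A(t)\|^2\le\Big(\int_0^t\|N^{1/2}\psi_A(u)\|\ud u\Big)^2\lesssim e^{\lambda t}.
\end{equation}
The first bound uses \eqref{eq:d1} and $N\le n$. The second uses Duhamel's formula and $\sum_I(\partial_IL)^2\le N$.

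\subsection{Fringe observables}
For an operator $a$ on $\h$, let $\cC a$ vanish on $\Omega$ and act on $\h^{\otimes r}$ as the sum of $a$ over the $r$ factors. Then $\cS a:=\sum_{d\ge0}\cC^da$ is the sum, over all nodes, of $a$ acting on the subtree below the node. The action below the $i$-th node in depth-first order is a direct sum of copies of $a$. Hence
\begin{equation}\label{eq:dfs}
\|(\cS a)f\|\le\|a\|\sum_{i\ge1}\|1_{rK+1\ge i}\,f\|.
\end{equation}

Let $b:=|\Omega^{\otimes r}\ra\la\Omega|+|\Omega\ra\la\Omega^{\otimes r}|$, so that $\ell=b+\cC\ell$. Put $N(t):=e^{-it\ell}Ne^{it\ell}$ and $a_t:=N(t)-\cC N(t)$. Then
\begin{equation}\label{eq:a}
N(t)=\cS a_t,\qquad a_0=|\Omega\ra\la\Omega|,\qquad\partial_ta_t=-i\cA a_t,\qquad\cA a:=[\ell,a]+[b,\cC a].
\end{equation}
Here we used $[\cC a,\cC a']=\cC[a,a']$, and that $[b,\cC N(t)]$ depends only on $N(t)\Omega=a_t\Omega$. Appendix \ref{app:tree} proves the following.

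\begin{prop}\label{prop:a}
There is $\eta>0$ such that $\|N^\eta a_t\|\le C_0m(t)$ for $t\ge0$. In particular $\|N\varphi(t)\|\le C_0m(t)$.
\end{prop}

We now define the analogue of $\cS$ at finite $n$. A labelled tree $\theta$ at $v$ \emph{fits} $x$ if $v$ is a leaf of $x$ and the other vertices of $\theta$ are free in $x$. We then call $\theta$ \emph{pendant} in $x+\theta$. Define $V_v:\h\otimes\cH\to\cH$ and $\cS_n$ by
\[V_v(f\otimes\mathbf e_x):=\sum_{\theta\text{ at }v\text{ fits }x}\bar f(\theta)\,\mathrm{He}_{x+\theta}\,\Gamma_\theta\psi_{S(x)},\qquad\cS_na:=\sum_vV_v(a\otimes1)V_v^*.\]
The operator $\cS_na_0$ counts the leaves, so $0\le N-\cS_na_0\le D$.

\begin{lemma}\label{lem:comm}
Let $a$ be self-adjoint and supported on $\{K\le\kappa\}$, with $\kappa\ge1$. Then
\begin{align*}
\|(\cS_na)Y\|&\lesssim\|a\|\,\|(\cK+\kappa)Y\|,\\
\big\|\big([L,\cS_na]-\cS_n\cA a\big)Y\big\|&\lesssim\kappa^3\|a\|\big(n^{-1/2}\|\cK^{3/2}Y\|+\|(\cK D)^{1/2}Y\|\big).
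\end{align*}
\end{lemma}

\begin{proof}
All the operators involved change $K$ by $O(\kappa)$. After a dyadic decomposition in $\cK+\kappa$, we may assume that every configuration has $O(s)$ edges, with $s\ge\kappa$. By \eqref{eq:bar}, we may estimate matrices whose columns are indexed by triples $(v,\theta,x)$ with $|\theta|\le\kappa$.

We use two counting facts. First, a configuration has at most two pendant trees at a given vertex. So the row $(V_v)_v$ has norm $O(\sqrt s)$, which is the first claim.

Second, a given vertex $w$ lies in $O(\kappa)$ pendant trees with at most $\kappa$ edges. To see this, take a connected set of $\kappa+1$ edges containing $w$, or the whole component of $w$ if it is smaller. The base $v$ of the tree is a vertex of this set, since otherwise the set would lie inside the tree.

Let $p_v$ be the projection on $\{d_v=1\}$. Then $p_vLp_v$ consists of the moves that avoid $v$. Let $Q_v(f\otimes Y)$ be $\la\Omega,f\ra$ times the sum of the prunings of $Y$ that free $v$ and leave a leaf at the point of attachment. Define $E_v$, on trees with $K\le\kappa$, by
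\[LV_v=V_v(\ell\otimes1+1\otimes p_vLp_v)+Q_v+E_v.\]
The operator $\sum_vV_vaQ_v^*$ grafts an edge at a leaf, then attaches $a\Omega$ at one of the $r$ new leaves. So it equals $\cS_n((\cC a)b)$. Therefore
\begin{equation}\label{eq:E}
[L,\cS_na]-\cS_n\cA a=\sum_v(E_vaV_v^*-V_vaE_v^*).
\end{equation}

We list the terms of $E_v$. The moves on $x+\theta$ that avoid the vertices of $\theta$ all appear in $V_v(1\otimes p_vLp_v)$. That operator has extra terms, in which $\theta$ uses a vertex that the move has just freed. The graftings and prunings inside $\theta$ give $V_v(\ell\otimes1)$ by \eqref{eq:inter}, with an error of norm $O(\sqrt s\,\kappa\min(1,s/n))$. The only other tree move that meets $\theta$ is the pruning of the edge of $x$ containing $v$. Apart from $Q_v$, what remains is given in the following table. All entries are $O(\sigma)$, and the counts are up to constants.

\begin{center}
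\begin{tabular}{|l|c|c|}
\hline
Term&Per column&Per row\\\hline
addition meeting $\theta$, not a grafting&$\kappa sn^{q-2}$&$s\kappa$\\
removal meeting $\theta$, not a pruning&$\kappa$&$s^2n^{q-2}\kappa$\\
$\theta$ uses a vertex just freed&$1$&$s\cdot\kappa sn^{q-2}$\\
pruning that frees $v$, from a vertex of degree $\ge4$&$1$&$Dn^r$\\
pruning of an isolated edge of $x$, from $v$&$1$&$\kappa Dn^r$\\\hline
\end{tabular}
\end{center}

For the rows of the first two lines, choose the edge and then use the second counting fact. In the third line, the removed edge is determined by $(\theta,x)$. Conversely, choose $(v,\theta)$, then an edge that meets both $\theta\setminus\{v\}$ and a non-free vertex outside $\theta$. In the fourth line, the edge is attached to one of at most $D$ vertices of degree at least $3$. In the last line, $\theta$ becomes a component without a root.

By the Schur test, the row $(E_v)_v$ is the sum of a part of norm $O(\kappa s/\sqrt n)$ and a part that preserves $D$ and is $O(\sqrt{\kappa D})$. The $V_v$ also preserve $D$. We conclude by \eqref{eq:E} and $\cK+\kappa\le2\kappa\cK$.
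\end{proof}

\subsection{Proof of Proposition \ref{prop:dilute}}
Let $u_1:=c_1\log n$. We take $c_1$ so small that every factor $e^{Cu_1}$ below is at most $n^{1/4}$. By independence of the factors and Proposition \ref{prop:a},
\begin{equation}\label{eq:var}
\|(N-km(t))\varphi(t)^{\otimes k}\|\le C_0\sqrt k\,e^{\lambda t}.
\end{equation}
For $t\le u_1$, Lemma \ref{lem:early} then gives \eqref{eq:d2} and $\|\cK\chi(t)\|\lesssim e^{\lambda t}$. We continue by a bootstrap. Assume that $\|\cK\chi(u)\|\le Be^{\lambda u}$ on $[0,t]$, with $B\ge1$.

\emph{Higher moments and defects.} By \eqref{eq:L},
\[\partial_u\|\cK^2\chi\|^2\le\la\chi,(C\cK^4-2\beta\cK^5)\chi\ra\lesssim\beta^{-2}\|\cK\chi\|^2.\]
Hence $\|\cK^2\chi\|\lesssim B\beta^{-1}e^{\lambda u}$. Lemma \ref{lem:D} and $D\psi_A=0$ give $\|D^{1/2}\chi\|\lesssim Be^{\lambda u}/\sqrt n$. By the Cauchy--Schwarz inequality and $\cK D\lesssim\cK^{3/2}D^{1/2}$,
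\begin{equation}\label{eq:gain}
n^{-1/2}\|\cK^{3/2}\chi(u)\|+\|(\cK D)^{1/2}\chi(u)\|\lesssim B\e_u^{1/16}e^{\lambda u}.
\end{equation}
By unitarity, $\|\psi_A(t)-\chi(t)\|\le\int_0^t\beta\|\cK\chi\|\lesssim B\e_t^{3/4}$. It remains to prove \eqref{eq:d2} for $t\ge u_1$ and to bound $B$.

\emph{An almost conserved observable.} Let $\kappa(u):=\e_u^{-c_2}$ with $c_2:=\min(\frac1{100},\lambda c_1)$. Then $\kappa(u)\le e^{\lambda u}$ for $u\ge u_1$. Let $\Pi_u:=\zeta(K/\kappa(u))$, where $\zeta$ is smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
\[\hat a_u:=\Pi_ua_{t-u}\Pi_u,\qquad\Phi_u:=\cS_n\hat a_u-km(t).\]
The operators $[\ell,\Pi_u]$, $\partial_u\Pi_u$ and $1-\Pi_u$ are uniformly bounded, and vanish on $\{K<\kappa/2-1\}$. So \eqref{eq:a} and Proposition \ref{prop:a} give
\[\|\hat a_u-a_{t-u}\|+\|\partial_u\hat a_u-i\cA\hat a_u\|\lesssim\kappa(u)^{-\eta}e^{\lambda(t-u)}.\]
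We compute
\[(\partial_u-iL+\beta\cK)(\Phi_u\chi)=\cS_n(\partial_u\hat a_u-i\cA\hat a_u)\chi+i\big(\cS_n\cA\hat a_u-[L,\cS_n\hat a_u]\big)\chi+\beta\,\cS_n([K,\hat a_u])\chi.\]
For $u\in[u_1,t]$, the right side has norm $O(B\e_u^ce^{\lambda t})$. This follows from Lemma \ref{lem:comm}, from \eqref{eq:gain}, and from $\beta\kappa\le n^{-1/2}$. The damped flow is a contraction, so
\begin{equation}\label{eq:mart}
\|\Phi_t\chi(t)\|\le\|\Phi_{u_1}\chi(u_1)\|+CB\e_t^ce^{\lambda t}.
\end{equation}

\emph{The value at $u_1$.} Put $f:=\varphi(u_1)^{\otimes k}$. We make three replacements in $(\cS_n\hat a_{u_1})\chi(u_1)$, each at a cost $O(n^{-c}e^{\lambda t})$.

First, we replace $\chi(u_1)$ by $\iota f$, using Lemmas \ref{lem:early} and \ref{lem:comm}.

Second, we replace $(\cS_n\hat a_{u_1})\iota f$ by $\iota(\cS\hat a_{u_1})f$. The pendant trees of a rooted forest are the subtrees below its nodes, and $f$ is invariant under reordering of children. So the two expressions differ only by a factor at each node, namely the proportion of labellings of the subtree that are injective and avoid the rest. This factor is $1-O(\cK^2/n)$, and the proof of \eqref{eq:dfs} bounds the error.

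Third, we replace $\hat a_{u_1}$ by $a_{t-u_1}$. Here $\kappa(u_1)$ is a positive power of $n$, while the sum in \eqref{eq:dfs} is $O(\|Nf\|\log n+\|N^2f\|/n)$.

Now $(\cS a_{t-u_1})f=e^{-i(t-u_1)\ell}N\varphi(t)^{\otimes k}$. By \eqref{eq:var},
\[\|\Phi_{u_1}\chi(u_1)\|\le(C_0\sqrt k+Cn^{-c})e^{\lambda t}.\]

\emph{Conclusion.} We have $\hat a_t=a_0$ and $\e_t\ge1/n$, and $\|D\chi\|$ is bounded by \eqref{eq:gain}. So \eqref{eq:mart} gives \eqref{eq:d2} with $CB$ in place of $C$. Since $\cK\le1+N+D$, we get $\|\cK\chi(t)\|\le(C+CB\e_t^c)e^{\lambda t}$. For $B$ large and then $\bar\e$ small, this improves the assumption. \qed

\section{Estimation of the small components}\label{sec:small}

Left multiplication by $\psi_j$ is $c_j+c_j^*$, where $c_j$ removes $j$ from a monomial. The $c_j$ satisfy the canonical anticommutation relations, and $N=\sum c_j^*c_j$. Define $P_\tau Y:=\sum_j\psi_j(\tau)\,c_jY$. The Cauchy--Schwarz inequality gives
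\begin{equation}\label{eq:P0}
\|P_\tau Y\|^2\le n\|N^{1/2}Y\|^2.
\end{equation}
We need the following improvement.

\begin{prop}\label{prop:P}
We have $\|P_\tau Y\|^2\lesssim ne^{C|\tau|}\la Y,(1+D+\cK^2/n)Y\ra$.
\end{prop}

Let $y_j\ge1$ be the number of vertices in the component of $j$, and set
\[w_j:=\min\big(y_j^2,\ 1+\sqrt{n/\cK}\big).\]
This operator acts on the Hermite index only, so it commutes with multiplication by $\psi_j$. We will show, for root sets of size at most $k+1$, that
\begin{equation}\label{eq:w}
\|w_je^{i\tau L}Y\|\le e^{C|\tau|}\|w_jY\|.
\end{equation}

At most $qK$ vertices lie in an edge, so $\sum_jw_j^2\lesssim n$. Multiplication by $\psi_j(\tau)$ is $e^{i\tau L}\psi_je^{-i\tau L}$. Using \eqref{eq:w} twice, we get $\sum_j\|w_j\psi_j(\tau)Y'\|^2\lesssim ne^{C|\tau|}\|Y'\|^2$. Each component contributes at most one to $\sum y_j^{-4}$, so
\[\sum_{j\in S(x)}w_j^{-2}\le k+D+N\cK/n.\]
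The proposition follows from $\la Y',P_\tau Y\ra=\sum_j\la w_j\psi_j(\tau)Y',w_j^{-1}c_jY\ra$.

\begin{proof}[Proof of \eqref{eq:w}]
By Gronwall's lemma, it suffices to bound $w_j^{-1}[L,w_j^2]w_j^{-1}$. Consider a move from $x$ to $x'=x+I$. Let $y,y'$ and $w,w'$ be the values of $y_j$ and $w_j$, and put $\tilde w:=\min(y'^2,1+\sqrt{n/\cK(x)})$. The entry of $L$ is multiplied by
\[|w'/w-w/w'|\lesssim\cK^{-1}+(\tilde w-w)/w.\]
The term $\cK^{-1}$ is controlled by \eqref{eq:L}. The other term vanishes unless $w=y^2$ and $y'>y$, and then $I$ has multiplicity one.

Given $x'$ and $y<y'$, at most $y$ edges $I$ are possible. Indeed, $x'$ contains a connected set of at most $y$ edges that covers $j$ and more than $y$ vertices, and $I$ must be one of them.

Suppose first that $I$ joins $r$ isolated vertices to the component of $j$. Then $y'=y+r$ and $(\tilde w-w)/w\lesssim1/y$. There are at most $yn^r$ such additions. The Schur test gives the bound $C\sigma y^{-1}\sqrt{yn^r\cdot y}\lesssim1$.

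There are $O(y\cK n^{r-1})$ other additions with $y'>y$. For them $(\tilde w-w)/w\le y^{-2}\sqrt{n/\cK}$. Their quadratic form is at most a constant times
\[\Big(\sum_{x,I}\frac{\sigma^2n}{y\cK}|Y(x)|^2\Big)^{1/2}\Big(\sum_{x',I}y^{-3}|Y(x')|^2\Big)^{1/2}\lesssim\|Y\|^2,\]
because $\sum_yy\cdot y^{-3}<\infty$.
\end{proof}

\section{Treatment of the main part}\label{sec:main}

We prove Theorem \ref{thm:field}. Apart from the time in $X=\psi_A(-t_n)$, all times stay bounded as $n\to\infty$.

\subsection{Construction of the field}
\begin{lemma}\label{lem:free}
In the norm of $\cH$, locally uniformly in $t$ and $s$,
\[\{\psi_j(t),\psi_l(s)\}=2\delta_{jl}G(t-s)+o(1),\qquad\frac1n\sum_j\psi_j(s)\psi_j(t)=G(t-s)+o(1).\]
\end{lemma}

\begin{proof}
We may take $s=0$. The anticommutator is $2c_l\psi_j(t)$. For $l\ne j$, its squared norm is $O(1/n)$ by exchangeability. Lemma \ref{lem:early} gives $c_j\psi_j(t)=G(t)+o(1)$, since the root of a nontrivial tree has even degree. Finally,
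\[\Big\|\sum_jc_j^*\psi_j(t)\Big\|^2\le\sum_j\|(N+1)^{1/2}\psi_j(t)\|^2=O(n).\qedhere\]
\end{proof}

Call \emph{test vector} a polynomial in the $F_n(t,s)$ applied to $X$. It is a finite combination of averages of products of unitaries. Multiplication by a unitary preserves the norm, so Lemma \ref{lem:free} can be used anywhere inside such a product.

Exchanging two factors $F_n$ exchanges two fermions on the left and two on the right. Hence the $F_n(t,s)$ commute on test vectors, up to $o(1)$. The moments in \eqref{eq:mom} are uniformly Lipschitz in the times, since $\|\partial_t\psi_j(t)\|\le1$. Along a subsequence, they converge to the moments of a family of commuting self-adjoint contractions. This family is a random field $F$ with values in $[-1,1]$. It is continuous in $L^2$, and we take a measurable version.

If $Y$ has the parity of $k$, then $(-1)^kY\psi_j=\psi_jY-2c_jY$. By Lemma \ref{lem:free},
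\begin{equation}\label{eq:FP}
G(t-s)-F_n(t,s)=\tfrac2n\,e^{isL}P_{t-s}e^{-isL}+o(1).
\end{equation}
The error is a uniformly bounded operator which, like its adjoint, tends to zero on test vectors. From \eqref{eq:P0} we get $\delta(t,s)^2\le2\delta(s,s)$ almost surely. The map $Y\mapsto Y^*$ exchanges the two times. With \eqref{eq:true}, this gives
\begin{equation}\label{eq:crude}
\delta(t,s)^2\le2\min\big(\delta(t,t),\delta(s,s)\big),\qquad\E\,\delta(t,t)\lesssim e^{\lambda t}.
\end{equation}

\subsection{The two-replica equation}
Fix $t_0<\min(t,s)$ and a test vector $Y$ given by a monomial. Let $M$ be the same monomial in $F$. We differentiate $\la Y,F_n(t,s)X\ra$ using
\[\partial_t\psi_j(t)=\sigma\sum_{I\ni j}J_I\xi_{I,j}(t),\qquad\xi_{I,j}:=i\Gamma_I\psi_j.\]
Here $\xi=\xi_{I,j}$ is a Hermitian monomial in the $r$ labels of $I\setminus\{j\}$. We move the origin of time to $t_0$, so that the integral in \eqref{eq:dJ} starts at $t_0$, and integrate by parts in $J_I$. Note that $\sigma^2\sum_{I\ni j}$ is asymptotically an average. There are four kinds of terms.

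\begin{enumerate}
\item The derivative falls on one of the two copies of $X$. By the Cauchy--Schwarz inequality and \eqref{eq:true}, the contribution is $O(\sigma n^{q/2-1}e^{\lambda(t_n+t_0)/2})=O(e^{\lambda t_0/2})$.
\item It falls on another fermion of $Y$. The label of that fermion lies outside $I$, except for a fraction $O(1/n)$ of the terms. The contribution is $o(1)$ by Lemma \ref{lem:free}.
\item It falls on $\psi_j(s)$. Since $\Gamma_I=-i\xi\psi_j$, Lemma \ref{lem:free} gives
\[\sigma^{-1}\partial_I\psi_j(s)=\int_{t_0}^sG(s-v)\xi(v)\ud v+o(1).\]
As $r$ is odd, the average of $(-1)^k\xi(t)X\xi(v)$ is $F_n(t,v)^rX+o(1)$.
\item It falls on $\xi(t)$. In the same way,
\[\sigma^{-1}\partial_I\xi(t)=-\frac12\int_{t_0}^t\{\xi(u),\xi(t)\}\,\psi_j(u)\ud u+o(1).\]
We average $\xi(u)\xi(t)^*$ over one label at a time, starting with the innermost pair. By Lemma \ref{lem:free}, the anticommutator has average $2G(t-u)^r+o(1)$.
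\end{enumerate}

Letting $n\to\infty$, we find, in the sense of distributions in $t$,
\[\E\,M\Big(\partial_tF(t,s)+\int_{t_0}^tG(t-u)^rF(u,s)\ud u-\int_{t_0}^sG(s-v)F(t,v)^r\ud v\Big)=O(e^{\lambda t_0/2}).\]
By \eqref{eq:root} below, the bracket vanishes when $F=G$. Subtract this identity and let $t_0\to-\infty$, using \eqref{eq:crude}. This gives
\[\E\,M\Big(\partial_t\delta(t,s)+\int_{-\infty}^tG(t-u)^r\delta(u,s)\ud u\Big)=\E\,M\int_{-\infty}^sG(s-v)(G^r-F^r)(t,v)\ud v.\]
Again by \eqref{eq:root}, convolution with $1_{t>0}G$ inverts the operator on the left. Since $M$ is arbitrary, \eqref{eq:SD} follows.

\subsection{Behaviour in the past}
Fix $(t,s)$ with $\e:=\e_{t_n+s}\le\bar\e$. Note that $\e$ is comparable to $e^{\lambda s}$. Let $\vartheta(x):=\operatorname{sgn}(x)|x|^{1/2}$ and $\mu:=\E|\delta(t,s)|^{3/2}$. By \eqref{eq:FP} and polynomial approximation of $\vartheta$,
\[\mu=\lim\big\la\vartheta(G-F_n)X,\tfrac2ne^{isL}P_{t-s}\,\psi_A(-t_n-s)\big\ra.\]
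Split $\psi_A(-t_n-s)$ into the damped vector and a remainder of norm $O(\e^{3/4})$. On the first, $P_{t-s}/n$ is $O(e^{C|t-s|}\e)$ in the limit, by Proposition \ref{prop:P} and \eqref{eq:d1}. For the second, move $P_{t-s}$ to the other side and use \eqref{eq:FP}. We obtain
\[\mu\lesssim e^{C|t-s|}e^{\lambda s}\mu^{1/3}+e^{3\lambda s/4}\mu^{1/2}.\]
Therefore $\|\delta(t,s)\|_{3/2}\lesssim e^{C|t-s|}e_\lambda$. For larger $s$ this bound is trivial.

We remove the factor $e^{C|t-s|}$ by using the equation. By \eqref{eq:crude} and the bound just proved on the diagonal, $\|\delta^2\|_{3/2}\lesssim e_\lambda$ and $\|\delta\|_{3/2}\lesssim e_{\lambda/2}$ everywhere. For fixed $\tau_0$, equation \eqref{eq:SD} thus reads
\[\delta=\cR\big(r1_{|t-s|>\tau_0}G^{r-1}\delta\big)+O(e_\lambda)\quad\text{in }L^{3/2}.\]
Since $G\to0$, we can choose $\tau_0$ so that the linear operator on the right has norm at most $\frac12$ for both weights $e_{\lambda/2}$ and $e_\lambda$. Iterating gives $\|\delta\|_{3/2}\lesssim e_\lambda$. So $F$ is admissible.

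Finally, let $U:=|N-km(t_n+t)|/n$ and $\e:=\e_{t_n+t}\le\bar\e$. At time $t_n+t$, Proposition \ref{prop:dilute} gives
\[\la\psi_A,U\psi_A\ra\le2\|U\chi\|+C\e^{3/2}\le(2C_0\sqrt k+C\e^c)\,\e.\]
By Proposition \ref{prop:m}, the left side converges to $\E|\frac12\delta(t,t)-ke^{\lambda t}|$, and $\e\le C_0e^{\lambda t}$. This proves \eqref{eq:lln} and Theorem \ref{thm:field}. \qed

\appendix

\section{The walk on trees}\label{app:tree}

Duhamel's formula for $\ell=b+\cC\ell$ gives the identities of \cite{RSS},
\begin{equation}\label{eq:root}
\varphi(t)=G(t)\Omega+i\int_0^tG(t-u)\varphi(u)^{\otimes r}\ud u,\qquad G'(t)=-\int_0^tG(t-u)^rG(u)\ud u.
\end{equation}
Hence $\tilde G(w)=1/(w+\tilde\Sigma(w))$, where $\tilde\Sigma(w):=\int(w-i\omega)^{-1}\rho^{*r}(\mathrm d\omega)$.

Operations on disjoint subtrees commute. So $[\ell_-,\ell_+]=N-N_c$, where $N_c\le N/r$ counts the internal nodes whose children are all leaves. Thus
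\[-[\ell,[\ell,N]]=2(r-1)(N-N_c)\ge\lambda_0^2N,\qquad\lambda_0^2:=2(r-1)^2/r.\]
Since $m'(0)=0$, the function $m$ is strictly increasing, and
\begin{equation}\label{eq:conv}
m(u)\le2e^{-\lambda_0(t-u)}m(t)\qquad(0\le u\le t).
\end{equation}

\subsection{Proof of Proposition \ref{prop:a}}
Let $x_t:=a_t\Omega=N(t)\Omega$, and let $\varsigma(x):=\sum_i\Omega\otimes\dots\otimes x\otimes\dots\otimes\Omega$, with $x$ in position $i$. Then $[b,\cC a_u]=|\Omega\ra\la\varsigma(x_u)|-|\varsigma(x_u)\ra\la\Omega|$. By \eqref{eq:a},
\begin{equation}\label{eq:duh}
a_t=|\varphi(-t)\ra\la\varphi(-t)|+\int_0^t\Big(i\,\big|e^{-i(t-u)\ell}\varsigma(x_u)\big\ra\big\la\varphi(u-t)\big|+\text{adjoint}\Big)\ud u.
\end{equation}
Apply this to $\Omega$, and write $x_u=m(u)\Omega+x_u^\perp$. We get $x=p+\mathcal Tx$, where
\begin{align*}
(\mathcal Tx)_t&:=i\int_0^tG(t-u)e^{-i(t-u)\ell}\varsigma(x_u^\perp)\ud u,\\
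p_t&:=G(t)\varphi(-t)+i\int_0^t\Big(rm(u)G(t-u)e^{-i(t-u)\ell}\Omega^{\otimes r}-\la\varsigma(x_u),\varphi(t-u)\ra\varphi(u-t)\Big)\ud u.
\end{align*}
We have $\la x_u,\varphi(v)\ra=\la\varphi(u),N\varphi(u+v)\ra$. So \eqref{eq:root} gives
\[|\la\varsigma(x_u),\varphi(t-u)\ra|\le r(t-u)\sqrt{m(u)m(t)}.\]
By interpolation, $\|N^\eta e^{it\ell}N^{-\eta}\|\le e^{C\eta|t|}$ for $0\le\eta\le1$. With \eqref{eq:conv}, we find $\|N^\eta p_t\|\lesssim m(t)$ for small $\eta$.

Next, $\|\varsigma(x^\perp)\|=\sqrt r\|x^\perp\|$. By Plancherel's theorem, the norm of $\mathcal T$ on $L^2(e^{-2zt}\mathrm dt;\h)$ is at most $\sqrt r\sup_\omega|\tilde G(z+i\omega)|$. This is less than one at $z=\lambda_0$:
\begin{itemize}
\item For $r\ge5$, use $|\tilde G|\le1/z$ and $\lambda_0^2>r$.
\item For $r=3$, we have $z^2=8/3$. Jensen's inequality gives $\operatorname{Re}\tilde\Sigma\ge z/(z^2+\omega^2+3)$. So $|\tilde G|^{-2}\ge\frac83(\frac{47}{44})^2>3$ for $|\omega|\le3$. For $|\omega|>3$, we have $|\tilde G|^{-1}\ge3-1/z>2$.
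\end{itemize}
By continuity, $\mathcal T$ is a strict contraction for some $z<\lambda_0$. For large $z$, it is also a contraction when $\h$ has the norm $\|N\cdot\|$. We interpolate between these two weighted $L^2$ spaces. For all small $\eta$, and a fixed $z<\lambda_0$, the operator $\mathcal T$ is then a strict contraction for the norm $\|N^\eta\cdot\|$. As $\mathcal T$ is causal,
\[\int_0^te^{-2zu}\|N^\eta x_u\|^2\ud u\lesssim\int_0^te^{-2zu}m(u)^2\ud u\lesssim e^{-2zt}m(t)^2.\]
Insert this in \eqref{eq:duh}, and use the Cauchy--Schwarz inequality with $C\eta<z$. \qed

\subsection{The growth rate}
Let $M_d(t,s):=\la\varphi(t),(\cC^da_0)\varphi(s)\ra$ for $t,s\ge0$, and $0$ otherwise. Then $\sum_dM_d(t,t)=m(t)$. By \eqref{eq:root},
\begin{equation}\label{eq:Md}
M_0(t,s)=1_{t,s\ge0}\,G(t)G(s),\qquad M_{d+1}=\cL M_d,\qquad\cL\delta:=\cR(rG^{r-1}\delta).
\end{equation}
Integrate against $e_{-z}e^{i\omega(t-s)}$, and then over $\omega$. This gives
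\[2\pi\int_0^\infty e^{-zt}M_d(t,t)\ud t=\la\sqrt{g_z},T_z^d\sqrt{g_z}\ra.\]
The operator $T_z$ is nonnegative, since $G^{r-1}\ge0$. It preserves positivity, and $g_z$ is continuous and positive. So the $d$-th root of the right side tends to $\Lambda(z):=\|T_z\|$.

As in \cite{Kin}, $\Lambda$ is log-convex, being a limit of log-convex functions. Also $\Lambda(z)\le4r/z^2$, while $\Lambda\ge1$ on $(0,\lambda_0)$ by \eqref{eq:conv}. So $\Lambda$ is strictly decreasing and equals $1$ at a unique $\lambda$. By convexity,
\begin{equation}\label{eq:gap}
1-\Lambda(z)\ge c(z-\lambda)\qquad(\lambda\le z\le\lambda+1).
\end{equation}
Thus $\int_0^\infty e^{-zt}m(t)\ud t$ is infinite for $z<\lambda$, and is $O(1/(z-\lambda))$ as $z\downarrow\lambda$.

Put $\mu(t):=e^{-\lambda t}m(t)$. Proposition \ref{prop:a} gives
\[m(t+s)=\la\varphi(s),(\cS a_t)\varphi(s)\ra\lesssim m(t)m(s).\]
By Fekete's lemma, $\mu\ge c$. Taking $z=\lambda+1/T$ gives $\int_0^T\mu\lesssim T$. So $\mu(t)+\mu(T-t)\lesssim1$ for some $t\in[0,T]$, and submultiplicativity gives $\mu(T)\lesssim1$.

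\subsection{The spectral measure}
\begin{lemma}\label{lem:ac}
The measure $\rho$ has an almost everywhere positive density. In particular $G(t)\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:dfs}, $\|N(t)f\|\lesssim e^{\lambda t}\|N^2f\|$. Take a translation-invariant Banach limit of $e^{-\lambda t}N(t)$ on the domain of $N^2$, and let $\Phi\ge0$ be its Friedrichs extension. This is a version of the size operator of \cite{GKZ}. It satisfies $\la\Omega,\Phi\Omega\ra>0$ and $e^{-is\ell}\Phi e^{is\ell}=e^{\lambda s}\Phi$. So $\ell$ and $\log\Phi$ obey the Weyl relations on $(\ker\Phi)^\perp$. By the Stone--von Neumann theorem, the absolutely continuous part $\rho_a$ of $\rho$ is nonzero.

The density $\rho_a^{*r}$ is lower semicontinuous. So $O:=\{\rho_a^{*r}>0\}$ is open, symmetric and nonempty. Taking boundary values in $\tilde G=1/(w+\tilde\Sigma)$ shows that $\rho_a>0$ almost everywhere on $O$. Hence $O$ contains its own $r$-fold sum. The $(r-1)$-fold sum is a neighbourhood of $0$, so $O=\R$.

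It follows that $\operatorname{Re}\tilde\Sigma$ is locally bounded below up to the imaginary axis. So $\tilde G$ is locally bounded there, and $\rho=\rho_a$.
\end{proof}

The last assertion of Proposition \ref{prop:m} is proved after Lemma \ref{lem:liou}.

\section{The two-replica equation}

\subsection{The linearized equation}
Let $v$ be multiplication by $(rG^{r-1})^{1/2}$, and let $R_z$ be convolution with $1_{t>0}e^{-zt/2}G(t)$. After conjugation by $e_z$, the operator $\cR$ becomes $R_z\otimes R_z$. Freezing one variable shows that $v(R_z\otimes1)$ and $(1\otimes R_z)v$ have norm $\Lambda(z)^{1/2}$ on $L^2(\R^2)$.

We have $\cL^d\cR=\cR v(v\cR v)^{d-1}v\cR$, and the convolution kernel of $R_z\otimes R_z$ is square integrable. So, for $z>\lambda$, the kernel of $\cG:=\sum_{d\ge0}\cL^d\cR$ from $(t',s')$ to $(t,s)$ is $O(e^{zy/2}/(1-\Lambda(z)))$, where $y:=t+s-t'-s'$. Choose $z=\lambda+1/(1+y)$ and use \eqref{eq:gap}. This gives
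\begin{equation}\label{eq:green}
|\cG(t,s;t',s')|\lesssim(1+y)\,e^{\lambda y/2}\,1_{t'<t,\,s'<s}.
\end{equation}

\begin{lemma}\label{lem:liou}
Suppose that $\delta=\cL\delta$ and $|\delta|\lesssim e_\lambda(1+(t+s)_+)^3$. Then $\delta$ is a multiple of a fixed function $\delta_*$, which satisfies $\delta_*(t,t)=e^{\lambda t}$.
\end{lemma}

\begin{proof}
Write $\delta=e_\lambda\,h(T,\tau)$, with $T=(t+s)/2$ and $\tau=t-s$. Then $h=(R_\lambda\otimes R_\lambda)v^2h$. This is a convolution equation in $T$ for a function with values in $C_0(\R_\tau)$, and its kernel decays exponentially. Its symbol at frequency $\alpha$ is
\[\cL_\alpha=\hat R(\tfrac\alpha2+p)\,\hat R(\tfrac\alpha2-p)\,v^2,\qquad\hat R(p):=\tilde G(\tfrac\lambda2+ip),\quad p=-i\partial_\tau.\]
It is compact on $C_0(\R)$, because $v\to0$.

Suppose that $f=\cL_\alpha f$ with $f\ne0$. Split $v^2$ into a compactly supported part and a small part. A Neumann series then shows that $f\in L^2$. So $vf=U_+U_-vf$, where $U_+:=v\hat R(\frac\alpha2+p)$ and $U_-:=\hat R(\frac\alpha2-p)v$ have norm one. Equality of norms forces $vf$ to be fixed by both $U_+U_+^*$ and $U_-^*U_-$. These are the conjugates of $vg_\lambda(p)v$ by $e^{\mp i\alpha\tau/2}$.

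The operator $vg_\lambda(p)v$ has the same nonzero eigenvalues as $T_\lambda$. By Lemma \ref{lem:ac}, $T_\lambda$ is compact and positivity improving, so the eigenvalue $1$ is simple. Hence $e^{i\alpha\tau}$ is constant on the support of $vf$, and $\alpha=0$. For $\alpha=0$, the function $f$ is unique up to a factor. Its Fourier transform can be taken positive and integrable, so $f(0)\ne0$.

Thus $1-\cL_\alpha$ has a smooth inverse for $\alpha\ne0$. So the Fourier transform of $h$ in $T$ is supported at $0$, and $h$ is a polynomial in $T$. It is bounded as $T\to-\infty$, hence constant.
\end{proof}

Let $M:=\sum_dM_d$. The functions $M(T+\cdot,T+\cdot)/m(T)$ are $O(e_\lambda)$. By \eqref{eq:Md}, they are locally equicontinuous for large $T$, and their limit points solve $\delta=\cL\delta$ with $\delta(0,0)=1$. So they converge to $\delta_*$. This gives $m(T+t)/m(T)\to e^{\lambda t}$, and completes the proof of Proposition \ref{prop:m}.

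\subsection{Proof of Theorem \ref{thm:class}}
\emph{Uniqueness.} Let $F$ be admissible, and set $\Theta:=G^r-F^r-rG^{r-1}\delta$. Then $\delta=\cL\delta+\cR\Theta$ and $|\Theta|\lesssim\delta^2$. Since $|\delta|\le2$, we have $\E|\Theta|\lesssim\min(e_\lambda,e_{3\lambda/2})$. By \eqref{eq:green},
\[\E|\cG\Theta|\lesssim\min\big(e_{3\lambda/2},\ e_\lambda(1+(t+s)_+)^3\big).\]
Apply Lemma \ref{lem:liou} to $\delta-\cG\Theta$, tested against bounded random variables. We get
\[\delta=2Y\delta_*+\cG\Theta,\qquad Y=\lim_{t\to-\infty}\tfrac12e^{-\lambda t}\delta(t,t)\ \text{ in }L^1.\]
Here $Y\ge0$, and $Y\in L^{3/2}$ by Fatou's lemma.

Let $F'$ be another admissible field with the same $Y$. Then $\delta-\delta'=\cG(\Theta-\Theta')$, and $|\Theta-\Theta'|\lesssim|\delta-\delta'|(|\delta|+|\delta'|)$. Fix a quadrant $(-\infty,T]^2$ and put $z:=3\lambda/4$. On the quadrant, \eqref{eq:SD} gives
\[|\delta|\le r\,e_z\iint_{(-\infty,T]^2}e_{-z}|\delta|,\]
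and the integral is almost surely finite. The same holds for $\delta'$. By \eqref{eq:green}, a bound $|\delta-\delta'|\le B_je_{jz}$ implies the next one, with $B_{j+1}\le CB_j/j^2$ for a random constant $C$. Letting $j\to\infty$ gives $F=F'$.

\emph{Existence.} For $t,s\ge0$, let $Z^\e(t,s):=\la\varphi(t),e^{-\e N}\varphi(s)\ra$, which is real and $1$-Lipschitz in each time. Let $\delta^\e:=G-Z^\e$ there, and $\delta^\e:=0$ elsewhere. By \eqref{eq:root},
\[\delta^\e=(1-e^{-\e})M_0+\cR\big(G^r-(G-\delta^\e)^r\big),\qquad|\delta^\e(t,s)|\le\e\sqrt{m(t)m(s)}.\]
Take $\e=\xi/m(T)$, shift both times by $T$, and let $T\to\infty$. Every limit point is a deterministic admissible field with $|\delta|\lesssim\xi e_\lambda$. Proposition \ref{prop:a} gives
\[\delta(t,t)=\xi e^{\lambda t}+O(\xi^2e^{2\lambda t}).\]
By uniqueness, the limit exists.

The measures in the theorem are tight, with total variation at most one. We have just shown that their Laplace transforms converge. So they converge to some $h_\tau$, the limit above is $Z_\xi$, and $\E W=1$. For any admissible $F$, the field $Z_{2Y}$ is admissible with the same $Y$. Hence $F=Z_{2Y}$.

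\emph{No mass at zero.} As $\xi\to\infty$, the $Z_\xi$ decrease in the order of positive definite kernels. The limit is $Z_\infty(t,s)=h_{t-s}(\{0\})$. It is the Fourier transform of an even measure $\pi$ with $0\le\pi\le\rho$, and $\pi\ne\rho$ because $\E W=1$. We show that $\pi=0$ by a testing argument in the manner of Brezis and Oswald \cite{BO}.

Let $\delta:=G-Z_1$. It is positive definite, and $|\delta|\lesssim\min(1,e^{\lambda t/2})\min(1,e^{\lambda s/2})$. For $0<z<\lambda$, let $c_z$ be $z$ divided by the length of the unit circle, and put
\[y_z(\omega):=c_z\iint e_{-z}\,e^{i\omega(t-s)}\,\delta(t,s)\ud t\ud s\ \ge0.\]
The Fourier transform of $y_z$ is $z\int e^{-zT}\delta(T+\frac\tau2,T-\frac\tau2)\ud T$. So $y_z\to\rho-\pi$ weakly as $z\to0$.

By Schur's product theorem, $G^r-Z_1^r-(G^{r-1}+Z_\infty^{r-1})\delta$ is positive definite. Hence \eqref{eq:SD} gives
\[y_z/g_z\ge y_z*\rho^{*(r-1)}+y_z*\pi^{*(r-1)}.\]
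Let $\rho_z$ be the convolution of $\rho$ with the Poisson kernel of width $z/2$. The real part of $\tilde G=1/(w+\tilde\Sigma)$ reads
\[\rho_z/g_z=c_z+\rho_z*\rho^{*(r-1)}.\]
Integrate the first relation against $\rho_z$, the second against $y_z$, and subtract. We find
\[\int y_z\,\big(\rho_z*\pi^{*(r-1)}\big)\le c_z\int y_z\longrightarrow0.\]
Suppose that $\pi\ne0$. By Lemma \ref{lem:ac}, $\rho*\pi^{*(r-1)}$ has a positive lower semicontinuous density. So $\rho_z*\pi^{*(r-1)}$ is bounded below on compact sets, uniformly for small $z$. This forces $\rho-\pi=0$, a contradiction. \qed

\end{document}
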